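\documentclass[a4paper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GG}{\mathbb G}
\newcommand{\DD}{\mathbb D}
\newcommand{\EE}{\mathbb E}
\newcommand{\MM}{\mathbb M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\pr}{\mathsf p}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tn}[1]{\vert\!\vert\!\vert #1\vert\!\vert\!\vert}

\title{Finite Time Blow-up of Smooth Solutions\\ of the Ideal Magnetohydrodynamic-$\alpha$ Model}
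\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The magnetohydrodynamic-$\alpha$ (MHD-$\alpha$) model was designed to regularize the MHD equations through its nonlinearity, without extra dissipation. We show that the modified nonlinearity alone does not prevent singularities. For every $\alpha>0$, in the periodic box of dimension two or three, there are arbitrarily small $C^\infty$ perturbations of a uniform magnetic field for which the solution of the unforced ideal MHD-$\alpha$ equations blows up in finite time. The magnetic field itself becomes unbounded. The same holds for the ideal two-dimensional Leray-$\alpha$-MHD model. The singularity is produced by a cascade of parametric resonances between Alfv\'en waves carried by nested thin layers. We also show that smooth perturbations of arbitrarily small energy can blow up within a time of order $\alpha$.
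\end{abstract}

\textbf{Keywords:} magnetohydrodynamic-$\alpha$ model; Leray-$\alpha$ model; inviscid regularization; finite time blow-up; Alfv\'en waves; parametric resonance.

\textbf{Mathematics Subject Classification:} 35B44, 35Q35, 76B03, 76F65, 76W05.

\section{Introduction}

The magnetohydrodynamic-$\alpha$ (MHD-$\alpha$) model of a conducting incompressible fluid is the system
\begin{align}\label{eq:model}
\begin{split}
&\partial_t v+(u\cdot\nabla)v+\vartheta\sum_j v_j\nabla u_j-\nu\Delta v+\nabla p=(B\cdot\nabla)B,\\
&\partial_t B+(u\cdot\nabla)B-(B\cdot\nabla)u-\eta\Delta B=0,\\
&v=(1-\alpha^2\Delta)u,\qquad \nabla\cdot u=\nabla\cdot B=0,
\end{split}
\end{align}
with $\vartheta=1$. Here $u$ is the filtered velocity, $B$ is the magnetic field, $p$ is the total pressure, $\alpha>0$ is the width of the filter, and $\nu,\eta\ge0$ are the viscosity and the magnetic diffusivity. In two dimensions the choice $\vartheta=0$ gives the Leray-$\alpha$-MHD model. Both systems were proposed by Linshiz and Titi \cite{LT}. The first is a special case of the Lagrangian-averaged equations of Holm \cite{Holm}.

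Linshiz and Titi proved that the three-dimensional MHD-$\alpha$ model is globally well-posed when $\nu,\eta>0$. Their guiding principle was that a good regularization should weaken the nonlinearity and leave the dissipation alone. They illustrated it with the Leray-$\alpha$ version of the Burgers equation, which has global smooth solutions with no viscosity at all. The corresponding test for \eqref{eq:model} is the ideal case $\nu=\eta=0$.

Much work has gone into reducing the dissipation in \eqref{eq:model}. In the plane, Fan and Ozawa \cite{FO} proved global regularity when only one of $\nu,\eta$ is positive. Yamazaki \cite{Yam} allowed fractional Laplacians whose powers add up to one. Ye \cite{Ye} showed that a magnetic diffusion $(-\Delta)^\beta$ with $\beta>1/2$ suffices when $\nu=0$, and that no dissipation is needed if the filter has order four. He asked what happens in the remaining range of exponents, which contains the ideal model. The two-dimensional ideal model is globally regular when $B=0$ \cite{OS}, and so is the Voigt regularization of the three-dimensional ideal MHD equations \cite{LaT}. To our knowledge, it has remained open, in both two and three dimensions, whether smooth solutions of \eqref{eq:model} with $\nu=\eta=0$ are global.

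The purpose of this paper is to show that, with periodic boundary conditions, they are not. We start from a uniform magnetic field and a $C^\infty$ velocity that is as small as we please in any given $C^s$ norm, and we obtain a magnetic field that becomes unbounded in finite time. There is no force and no boundary.

Our construction adds, one at a time, waves of increasing frequency, each of which is amplified by its predecessors. This strategy is due to C\'ordoba and Mart\'inez-Zoroa \cite{CM1,CM2}, who used it for forced equations. It recently led to unforced blow-up from smooth data for the three-dimensional Euler equations, in the work of OpenAI \cite{OAI} and of Alp\"oge, Buckmaster and Coiculescu \cite{ABC}, and for the porous media equation \cite{Dai,Zheng}. As in \cite{OAI,ABC}, our building blocks are plane waves of Craik--Criminale type \cite{CC,LH} with a sharply peaked profile. The results for the Euler equations say nothing about $\alpha>0$, since the whole cascade takes place below the filter scale. Two new ingredients are needed there.

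The first is the amplification mechanism. At short wavelengths, an Alfv\'en wave of \eqref{eq:model} is an oscillator whose frequency $1/r$ does not depend on the wavelength. Here $r$ is the length of a material vector tangent to the wave front. A large wave with normalized amplitude $\psi(t)$ changes this length, for a slightly tilted front, from $r$ to $r(1-\psi)$. We use this rule twice in each cycle. First we let $\psi$ approach $1$, so that the next wave oscillates very many times in a short interval. Then we give that wave a small normalized amplitude, and it drives the following two waves by parametric resonance. The resonance is of second order and has no free tuning parameter. Its instability comes down to the inequality $|\frac12-\frac{\sigma^2}3|<\frac\sigma4$ for $\sigma=1+\frac\vartheta2$.

The second ingredient is the control of errors. In \cite{OAI,ABC,Dai} it rests on a one-sided bound for the pressure Hessian. We have no such bound, and Gronwall's inequality allows errors to grow much faster than our waves. Instead we concentrate each wave on a periodic family of very thin layers, and we measure Gevrey regularity by a word length on the lattice $\Z^2$. Frequencies of moderate word length are either low or almost parallel to one of the last four wave vectors. On these frequencies the linearized equations decouple into ordinary differential equations and a harmless low-frequency part. All other frequencies are absorbed by a slowly decreasing Gevrey radius.

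Section 2 contains the Lagrangian formulation and the basic lemmas. In section 3 we prove the blow-up theorem. In section 4 we show that the blow-up time can be of order $\alpha$. Section 5 discusses the scope of the results.

\section{Functional Setting and Preliminaries}

From now on $\nu=\eta=0$, $\vartheta\in\{0,1\}$ and $\sigma=1+\vartheta/2$. We work on $\T^2=(\mathbb R/2\pi\Z)^2$ with normalized measure. The letter $C$ denotes constants that depend only on $\alpha$, and $x\simeq y$ means $y/C\le x\le Cy$. Size parameters such as $P$ are at least $2$. We write $(\nabla u)_{ij}=\partial_ju_i$ and $x\otimes y=xy^T$, and we take the divergence of a matrix row by row. A dot is a time derivative. The norm of an operator on $L^2$ is $\|\cdot\|$. Functions are identified with multiplication operators.

\subsection{Lagrangian formulation}

Let $F^\sharp$ be the cofactor matrix of a $2\times2$ matrix $F$. It is linear in $F$, and it equals $F^{-T}$ when $\det F=1$. The \emph{jet} of a matrix field $F(t,a)$ and a scalar field $\pr(t,a)$ is $J=(F,\dot F,\ddot F,\pr)$. Put
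\[
M=\dot FF^{\sharp T},\qquad
\Sigma=\big(\ddot FF^{\sharp T}+\vartheta M^TM-MM^T-\pr I\big)F^\sharp+Fe_1\otimes e_1 .
\]
Let $\EE$ be the spatial mean. Let $\GG=\nabla\Delta^{-1}\dv$ be the orthogonal projection of matrix fields onto gradients, and let $\DD=\alpha^{-2}(-\Delta)^{-1}$. Both $\GG$ and $\DD$ vanish on constants. Define
\begin{equation}\label{eq:N}
\cN(J)=\Big((I-\GG+\DD)\ddot F+\GG\Sigma,\ \ \partial_t^2\det F+\EE\pr\Big).
\end{equation}
Since $\partial_t^2\det F=F^\sharp:\ddot F+2\det\dot F$, this is a sum of bounded Fourier multipliers applied to polynomials in $J$.

\begin{definition}
A real jet $J$, continuous in time with values in $C^\infty(\T^2)$, is a \emph{solution} if $\cN(J)=0$, $F(0)=I$ and $\dot F(0)=\nabla u^{in}$, where $u^{in}$ is divergence free and has mean zero.
\end{definition}

The next lemma adapts the usual Lagrangian form of the averaged Euler equations, see \cite{Shk}.

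\begin{lemma}\label{lem:lagr}
If $J$ is a solution, then $F=\nabla X$ for a family $X(t)$ of area-preserving diffeomorphisms of $\T^2$. The fields $u=\dot X\circ X^{-1}$ and $B=\alpha(Fe_1)\circ X^{-1}$ form a smooth solution of \eqref{eq:model} with data $(u^{in},\alpha e_1)$. Smooth periodic solutions of \eqref{eq:model} are unique in dimensions two and three.
\end{lemma}

\begin{proof}
Applying $I-\GG$ to the first component of \eqref{eq:N} gives $(I-\GG)\ddot F=0$. Hence $F=\nabla X$ with $X=a+Y$, $\EE Y=0$. Then $\EE\det F=1$, so the second component gives $\EE\pr=0$ and $\det F=1$. Thus $X$ is a local diffeomorphism of degree one, hence a diffeomorphism. The field $B$ solves the induction equation, and the divergence of the first component of \eqref{eq:N} gives $\alpha^{-2}\ddot Y=\dv\Sigma$.

Let $D_t=\partial_t+u\cdot\nabla$ and $M=\nabla u$. In any dimension $D_t\Delta u=\Delta D_tu-\dv(M^2+MM^T)$, and $M^T\Delta u-\dv(M^TM)$ is a gradient. So the momentum equation is equivalent to
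\begin{equation}\label{eq:euler}
(1-\alpha^2\Delta)D_tu+\alpha^2\dv\big(M^2+MM^T-\vartheta M^TM\big)+\nabla\tilde p=\dv(B\otimes B).
\end{equation}
In two dimensions $M^2$ is a multiple of $I$. By the Piola identity, \eqref{eq:euler} is then the equation $\alpha^{-2}\ddot Y=\dv\Sigma$. Smoothness in time follows from the equations. Uniqueness follows from \eqref{eq:euler} and the induction equation, by the energy estimate in $H^1\times L^2$ for the difference of two solutions.
\end{proof}

For a slope $c$ with $|c|\le C$, let $\tau=(c,1)$ and $k=(1,-c)$. We denote by $\cN^c$ the expression \eqref{eq:N} with $\GG,\DD,\EE$ replaced by
\[
\GG^cH=|k|^{-2}Hk\otimes k,\qquad \DD^c=0,\qquad \EE^c=0 .
\]
It acts pointwise in $a$. If $N\ge1$, $Nk\in\Z^2$, $l\in\Z\setminus\{0\}$ and $\MM\in\{\GG,\DD,\EE\}$, then
\begin{equation}\label{eq:symbol}
\text{the symbol of $\MM-\MM^c$ at the frequency $lNk+n$ is }O\big((1+|n|)/N\big).
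\end{equation}

We write the derivative of $\cN$ at $J$ as
\[
\cN'[J](H,\dot H,\ddot H,\varpi)=S(\ddot H,\varpi)+R(H,\dot H).
\]
The operator $S$ depends only on $F$. When it is invertible, the homogeneous linearized system is an ordinary differential equation $\dot U=\cA[J]U$ for $U=(H,\dot H)\in L^2$. We define $S^c$, $R^c$ and $\cA^c[J]$ from $\cN^c$ in the same way.

\begin{lemma}\label{lem:stokes}
Let $F$ be smooth and $|F|\le P$. If $F=I+\nabla Y$ and $\frac12\le\det F\le2$, then $\|S^{-1}\|\le P^C$. If $\det F=1$, then $\|(S^c)^{-1}\|\le P^C$.
\end{lemma}

\begin{proof}
We have $S(H,\varpi)=\big((I-\GG+\DD)H+\GG(HF^{\sharp T}F^\sharp-\varpi F^\sharp),\,F^\sharp:H+\EE\varpi\big)$. The first component determines $(I-\GG)H$, so we may assume that $H=\nabla W$ with $\EE W=0$. Since $\dv F^\sharp=0$, the mean of the second component determines $\EE\varpi$, which does not enter the first. What remains is a saddle point problem. Its quadratic form $\int|\nabla WF^{\sharp T}|^2+\alpha^{-2}|W|^2$ is coercive with constant $P^{-C}$. Its constraint is
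\[
F^\sharp:\nabla W=\det F\,\big(\dv(W\circ X^{-1})\big)\circ X,\qquad X=a+Y,
\]
which has a right inverse of norm at most $P^C$ from mean-zero $L^2$ functions to $H^1$. The Lax--Milgram lemma on the kernel of the constraint gives $W$, and duality gives $\varpi$.

For $S^c$ the data determine $H\tau$. With $x=Hk/|k|^2$ and $y=F^\sharp k$, they then determine $|y|^2x-\varpi y$ and $x\cdot y$, and hence $x$ and $\varpi$.
\end{proof}

\subsection{Plane layers and the amplitude equation}

For a positive function $r(t)$, the \emph{amplitude equation} is
\begin{equation}\label{eq:amp}
r^2\ddot\xi+(2\sigma+1)r\dot r\dot\xi+\xi=0 .
\end{equation}
In terms of $z=r^\sigma(\xi-ir\dot\xi)$ it reads
\begin{equation}\label{eq:z}
\dot z=\frac ir z+\sigma\frac{\dot r}r\,\bar z .
\end{equation}
This is a trace-free real linear system in the plane. Let $\Phi_r(t,s)$ be its propagator. Let $z_r$ be the solution with $z_r(0)=-i$, and let $\xi_r=r^{-\sigma}\operatorname{Re}z_r$, so that $\xi_r(0)=0$. For every nonzero solution,
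\begin{equation}\label{eq:polar}
\big|\partial_t\log|z|\big|\le\sigma|\partial_t\log r|,\qquad
\partial_t\arg z=\frac{1-\sigma\dot r\sin(2\arg z)}r .
\end{equation}
The critical points of $\xi$ are the times at which $z$ is real, and $\arg z$ is increasing at these times. So an interval contains at most $1+\int(1+|\dot r|)r^{-1}dt$ of them.

\begin{definition}
A function $r$ on $[0,T]$ is \emph{$P$-regular} if it is positive and $T$, $\|r\|_{C^1}$, $\|1/r\|_{L^\infty}$ are at most $P$. A $P$-regular function is \emph{$(P,\Gamma)$-bounded} if $|\Phi_r(t,s)|\le Pe^{\Gamma(t)-\Gamma(s)}$ for $s\le t$. It is \emph{$P$-monotone} if $|z_r(s)|\le P|z_r(t)|$ for $s\le t$.
\end{definition}

\begin{lemma}\label{lem:layer}
Let $J(t)$ be a jet at a fixed point $a$, with $\det F=1$ and $|J|\le P$. Let $r=|F\tau|$.
\begin{enumerate}
\item[(i)] If $\zeta$ solves \eqref{eq:amp}, then $\tilde F=F+\zeta F\tau\otimes k$ has determinant one, and there is $\tilde\pr$ such that $\cN^c(\tilde J)=\cN^c(J)$. The difference $\tilde J-J$ is a polynomial in $J,r^{-2},\zeta,\dot\zeta$ that vanishes when $\zeta=\dot\zeta=0$.
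\item[(ii)] If $r$ is $(P,\Gamma)$-bounded and $\Gamma$ is nondecreasing, then the propagator of $\cA^c[J]$ from $s$ to $t\ge s$ has norm at most $P^Ce^{\Gamma(t)-\Gamma(s)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The vectors $f=F\tau$ and $f^\perp=F^\sharp k$ are orthogonal and have length $r$. They satisfy $\dot f=Mf$ and $\dot f^\perp=-M^Tf^\perp$. Also $\ddot FF^{-1}=\dot M+M^2$, and $M^2$ is a multiple of $I$. Hence
\[
f\cdot\Sigma k=\partial_t(f\cdot Mf^\perp)-(1-\vartheta)\dot f\cdot Mf^\perp+f\cdot Fe_1 .
\]
For any $\zeta(t)$, replacing $F$ by $F(I+\zeta\tau\otimes k)$ leaves $\det F$, $f$ and $f^\perp$ unchanged. It adds $\dot\zeta f\otimes f^\perp$ to $M$ and $\zeta f$ to $Fe_1$. So it adds exactly
\begin{equation}\label{eq:incr}
r^2\big(r^2\ddot\zeta+(3+\vartheta)r\dot r\dot\zeta+\zeta\big)
\end{equation}
to $f\cdot\Sigma k$. Note that $3+\vartheta=2\sigma+1$. The pressure enters $\Sigma k$ as $-\pr f^\perp$, so it can be changed to keep $f^\perp\cdot\Sigma k$ fixed. This proves (i).

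The linearized equations give $\ddot H\tau=0$ and $\partial_t^2(F^\sharp:H)=0$. Write $H=\zeta f\otimes k+H_1$ with $H_1=|\tau|^{-2}H\tau\otimes\tau+\zeta_1f^\perp\otimes k$. Then $F^\sharp:H=|\tau|^{-2}H\tau\cdot F^\sharp\tau+r^2\zeta_1$, so $\|H_1\|_{C^2[s,T]}\le P^C|U(s)|$. By \eqref{eq:incr}, $\zeta$ solves \eqref{eq:amp} with a right-hand side bounded by $P^C|U(s)|$. Duhamel's formula gives (ii).
\end{proof}

The same computation with $c=0$ shows that the Alfv\'en wave
\begin{equation}\label{eq:alfven}
F_0=I+\zeta_0\,e_2\otimes e_1,\quad \pr_0=\vartheta(I-\EE)\dot\zeta_0^2,\quad
\zeta_0=-\eps_0\sin(\omega_0t)\cos a_1,\quad \omega_0=(1+\alpha^{-2})^{-1/2},
\end{equation}
is a solution for every $\eps_0$. Indeed $\Sigma e_1=(1+\vartheta\dot\zeta_0^2-\pr_0,\ \ddot\zeta_0+\zeta_0)$ and $(I+\DD)\ddot\zeta_0+\zeta_0=0$.

We need three facts about ordinary differential equations.

\begin{lemma}\label{lem:pert}
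There is $C_0$ such that the following holds whenever $\|\tilde r-r\|_{C^1}\le\delta\le P^{-C_0}$. If $r$ is $(P,\Gamma)$-bounded, then $\tilde r$ is $(2P,\Gamma)$-bounded. If $r$ is $P$-monotone, then $\tilde r$ is $2P$-monotone and $|z_{\tilde r}-z_r|\le P^C\delta|z_r|$.
\end{lemma}

\begin{proof}
The coefficients of \eqref{eq:z} change by at most $P^C\delta$, so the first claim follows from Duhamel's formula. The second follows in the same way once we know that $|\Phi_r(t,s)|\le P^C|z_r(t)|/|z_r(s)|$. To see this, write a solution as $(x+iy)z_r$. The Wronskian $y|z_r|^2$ is constant, so $|y(t)|\le P^2|y(s)|$ for $t\ge s$. Moreover $|\dot x|\le P^C|y|$.
\end{proof}

\begin{lemma}\label{lem:cone}
Let $\eps$ be small and $|\omega|\le1$. Let $\gamma(t),e(t)\ge0$ with $\int e\le\eps$. Suppose that $y=(y_+,y_-)\ne0$ satisfies $|\dot y_\pm\mp\omega\gamma y_\pm|\le C(\eps\gamma+e)|y|$. Then, for $s\le t$,
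\[
\log\frac{|y(t)|}{|y(s)|}\le(1+C\eps)\int_s^t\gamma+C .
\]
If $\omega=1$ and $|y_-|\le2|y_+|$ at the initial time, then the left-hand side is also at least $(1-C\eps)\int_s^t\gamma-C$.
\end{lemma}

\begin{proof}
The upper bound is Gronwall's inequality. If $\omega=1$, the ratio $x=|y_-/y_+|$ satisfies $\dot x\le-2\gamma x+C(\eps\gamma+e)\le Ce$ while $1\le x\le3$. Hence $x<3$ at all times, and $\partial_t\log|y_+|=\gamma+O(\eps\gamma+e)$.
\end{proof}

The third fact is the source of the instability. Set
\begin{equation}\label{eq:ab}
\mathsf a=\frac12-\frac{\sigma^2}3,\qquad \mathsf b=\frac\sigma4 .
\end{equation}
Thus $(\mathsf a,\mathsf b)=(-\frac14,\frac38)$ if $\vartheta=1$, and $(\mathsf a,\mathsf b)=(\frac16,\frac14)$ if $\vartheta=0$. In both cases $|\mathsf a|<\mathsf b$.

\begin{lemma}\label{lem:normal}
Let $r\in C^2$ and let $\psi$ solve \eqref{eq:amp}. Write $'=r\partial_t$, $\beta=\sigma\dot r$ and $w=\psi-i\psi'$, and suppose that $|w|$ and $|\beta|$ are small. There is a real linear change of unknown $Z=\big(I+O(|w|+|\beta|)\big)V$ that transforms equation \eqref{eq:z} for the coefficient $r(1-\psi)$ into
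\[
V'=iV+i\mathsf a|w|^2V+i\mathsf bw^2\bar V+O\big((|w|^3+|\beta||w|+\beta^2+|\beta'|)|V|\big).
\]
\end{lemma}

\begin{proof}
We have $w'=iw+\beta(\bar w-w)$. The equation for $Z$ is
\[
Z'=iZ+\beta\bar Z+\frac{\mathcal LZ}{1-\operatorname{Re}w},\qquad
\mathcal LZ=\frac i2(w+\bar w)Z-\frac{i\sigma}2(w-\bar w)\bar Z .
\]
Along $w'=iw$, $V'=iV$, the operation $x\mapsto x'-ix$ multiplies $w^l\bar w^nV$ by $i(l-n)$ and $w^l\bar w^n\bar V$ by $i(l-n-2)$. We substitute $Z=V+\frac i2\beta\bar V+\mathcal K_1V+\mathcal K_2V$, where $\mathcal K_2$ is quadratic in $w,\bar w$ and
\[
\mathcal K_1V=\frac12(w-\bar w)V+\frac\sigma2w\bar V-\frac\sigma6\bar w\bar V .
\]
This removes the terms $\beta\bar V$ and $\mathcal LV$. The terms of second order in $w$ are $(\operatorname{Re}w)\mathcal LV+\mathcal L\mathcal K_1V$. We choose $\mathcal K_2$ to remove all of them except the multiples of $|w|^2V$ and $w^2\bar V$. In $(\operatorname{Re}w)\mathcal LV$ these two monomials have coefficients $\frac i2$ and $-\frac{i\sigma}4$. In $\mathcal L\mathcal K_1V$ they have coefficients $-\frac{i\sigma}2(\frac\sigma2+\frac\sigma6)$ and $\frac{i\sigma}4+\frac{i\sigma}4$. The sums are $i\mathsf a$ and $i\mathsf b$. All remaining terms have the stated size.
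\end{proof}

\subsection{Gevrey norms associated with a length}

A \emph{length} is an even subadditive function $d:\Z^2\to[0,\infty)$ with $d(0)=0$ and $|n|\le\Omega\,d(n)$ for some $\Omega\ge1$. Put $\Lambda=\sqrt d$, which is also subadditive. For $0<\rho\le1$ let
\[
\|f\|_\rho^2=\sum_ne^{2\rho\Lambda(n)}|\hat f(n)|^2,\qquad \Theta_\rho^2=\sum_ne^{-\rho\Lambda(n)} .
\]
An operator on (vector-valued) $L^2$ has \emph{width} $b$ if its Fourier matrix entries $\cT_{nn'}$ vanish whenever $\Lambda(n-n')>b$. Define
\[
|\cT|_\rho=\inf\Big\{\sum_le^{\rho b_l}\|\cT_l\|:\ \cT=\sum_l\cT_l,\ \ \cT_l\text{ has width }b_l\Big\}.
\]
Widths add under composition, so this is a Banach algebra norm. It is invariant under adjoints. It dominates $\|\cT\|$, with equality for Fourier multipliers. It does not increase when $d$ or $\rho$ decreases. Part (iii) below is the classical argument for inverses of band matrices \cite{DMS,Jaf}.

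\begin{lemma}\label{lem:gevrey}\mbox{}
\begin{enumerate}
\item[(i)] $\|\cT f\|_\rho\le|\cT|_\rho\|f\|_\rho$, and $\|f\|_{C^s}\le C_s(\Omega/\rho^2)^s|f|_\rho$ for integers $s\ge0$.
\item[(ii)] Let $0<\theta<1$. Then $\|f\|_{\theta\rho}\le\|f\|_{L^2}^{1-\theta}\|f\|_\rho^\theta$ and $|\cT|_{\theta\rho}\le3\|\cT\|^{1-\theta}|\cT|_\rho^\theta$.
\item[(iii)] If $|\cT|_\rho\le P$ and $\|\cT^{-1}\|\le P$, then $|\cT^{-1}|_{\rho/(4P^4)}\le CP^3$.
\item[(iv)] $|f|_{\rho/2}\le\Theta_\rho\|f\|_\rho$ and $\|fg\|_\rho\le2\Theta_\rho\|f\|_\rho\|g\|_\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\phi$ be a real multiplier with $|\phi(n)-\phi(n')|\le b$ whenever $\cT_{nn'}\ne0$. Let $f,g$ be trigonometric polynomials of unit $L^2$ norm. The function $x\mapsto\langle e^{x\phi}\cT e^{-x\phi}f,g\rangle$ is entire of exponential type $b$, and is bounded by $\|\cT\|$ on the imaginary axis. By the Phragm\'en--Lindel\"of theorem it is at most $e^{\rho b}\|\cT\|$ at $x=\rho$. By Bernstein's inequality its derivative at $0$ is at most $b\|\cT\|$. The choice $\phi=\Lambda$ gives the first claim. The choices $\phi=n_1,n_2$ show that, if $\cT$ has width $b$, then $[\partial_i,\cT]$ has width $b$ and norm at most $\Omega b^2\|\cT\|$. Iterating gives the second claim.

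(ii) The first inequality is H\"older's. For the second, take a decomposition of $\cT\ne0$ with weighted sum $y$, and define $b$ by $e^{-\rho b}y=\|\cT\|$. The terms with $b_l>b$ have total norm at most $\|\cT\|$, and they contribute at most $e^{-(1-\theta)\rho b}y$ to $|\cT|_{\theta\rho}$. The sum of the other terms has width $b$ and norm at most $2\|\cT\|$.

(iii) The operator $\mathcal D=I-P^{-2}\cT^*\cT$ satisfies $\|\mathcal D\|\le1-P^{-4}$ and $|\mathcal D|_\rho\le2$. By (ii), $|\mathcal D^l|_{\rho/(4P^4)}\le3\exp(-lP^{-4}/2)$. Now sum the series $\cT^{-1}=P^{-2}\sum_l\mathcal D^l\cT^*$.

(iv) We have $|f|_{\rho/2}\le\sum e^{\rho\Lambda/2}|\hat f|\le\Theta_\rho\|f\|_\rho$. For the product, combine this with Young's inequality and the bound $\Lambda(n+n')\le\Lambda(n)+\frac12\Lambda(n')$, which holds when $\Lambda(n')\le\Lambda(n)$.
\end{proof}

\section{Finite time blow-up}

\begin{theorem}\label{thm:main}
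Let $\alpha>0$, $b\ne0$, $\vartheta\in\{0,1\}$ and $\nu=\eta=0$, and consider \eqref{eq:model} on $\T^2$ or $\T^3$. For every $s\in\mathbb N$ and $\delta>0$ there is a divergence free $u^{in}\in C^\infty$ with mean zero and $\|u^{in}\|_{C^s}\le\delta$ that has the following property. The unique smooth solution with data $(u^{in},be_1)$ exists on a finite interval $[0,T^*)$, and
\begin{equation}\label{eq:blow}
\limsup_{t\to T^*}\|B(t)\|_{L^\infty}=\infty,\qquad \int_0^{T^*}\|\nabla u(t)\|_{L^\infty}\,dt=\infty .
\end{equation}
\end{theorem}

A solution on $\T^2$ is also a solution on $\T^3$ that does not depend on $x_3$. By rescaling time and changing the sign of $B$, we may assume that $b=\alpha$. The second statement in \eqref{eq:blow} follows from the first and the induction equation. By Lemma \ref{lem:lagr}, it therefore suffices to construct a solution $J$ on a finite interval $[0,T^*)$, with small $\dot F(0)$, for which $Fe_1$ is unbounded.

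\subsection{Parameters and induction hypotheses}

Let $\lambda_{-2}$ be large, and for $j\ge-2$ put
\[
\lambda_{j+1}=\lambda_j^8,\qquad P_j=e^{\lambda_j},\qquad m_j=e^{\lambda_j^6},\qquad A_j=\lceil e^{\lambda_j^7}\rceil .
\]
For even $j\ge-2$ put
\[
q_{j+2}=\lceil\exp(m_j\lambda_j^{-8})\rceil,\qquad q_{j+3}=\lceil\exp(m_j\lambda_j^{-7})\rceil,
\]
and let $L_j=\log q_j$. Roughly, the $j$th wave has amplitude $A_j$ and occupies a fraction at most $1/q_j$ of the torus. For any fixed $C$, if $\lambda_{-2}$ is large enough, then for all $j\ge0$
\begin{equation}\label{eq:par}
\begin{gathered}
P_j^C\le m_j,\qquad m_j^C\le A_j,\qquad A_j^C\le P_{j+1},\qquad (q_0\cdots q_{j-1})^C\le q_j\le e^{P_j},\\
A_j^{C(j+1)}\le q_{\max(j-3,0)},\qquad P_j^C\le L_{j+3}.
\end{gathered}
\end{equation}
These follow directly from the definitions. For the fifth, note that $\lambda_j$ is a fixed power of $\lambda_{j-6}$, while $m_{j-6}$ is exponentially large in $\lambda_{j-6}$. All constants below are independent of $j$ and $\lambda_{-2}$.

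We start from the solution $J_0$ given by \eqref{eq:alfven}, with $0\le\eps_0\le1$, and from a rational slope $c_0$ with $|c_0|\le C$ and denominator at most $P_0$. They are chosen in section \ref{sec:limit}. Let
\[
c_{j+1}=c_j-1/A_j,\qquad \tau_j=(c_j,1),\qquad k_j=(1,-c_j).
\]
Let $N_j$ be $q_j^2$ times the denominator of $c_j$. Then $q_j^2\le N_j\le P_jq_j^2$ and $\kappa_j=N_jk_j\in\Z^2$. The profile of the $j$th wave is the normalized Fej\'er kernel
\[
g_j(a)=\Big|\frac1{q_j}\sum_{l=0}^{q_j-1}e^{il\kappa_j\cdot a}\Big|^2 .
\]
It satisfies $0\le g_j\le1=g_j(0)$ and $\EE g_j=1/q_j$, and its Fourier coefficients are nonnegative. We use the word lengths
\begin{equation}\label{eq:length}
d_j(n)=\min\Big\{|n_1'|+q_0|n_2'|+\sum_{i<j}\frac{|l_i|}{q_i}:\ n=n'+\sum_{i<j}l_i\kappa_i,\ \ n'\in\Z^2,\ l_i\in\Z\Big\}.
\end{equation}
They decrease with $j$, and $g_j$ has width $1$ for $d_{j+1}$. We have $|n|\le\Omega_jd_j(n)$, where $\Omega_0=1$ and $\Omega_j=q_{j-1}^4\le q_j^{0.01}$.

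We construct solutions $J_j$ on $[0,T_j]$, where $P_0\ge T_0\ge T_1\ge\dots\ge1$, and continuous functions $\Gamma_j$. These satisfy $\Gamma_j(0)=0$ and $\Gamma_j\le P_j$, and both $\Gamma_0$ and all differences $\Gamma_{j+1}-\Gamma_j$ are nondecreasing. Put
\[
r_j(t,a)=|F_j(t,a)\tau_j|,\qquad z_j=z_{r_j(\cdot,0)},\qquad \xi_j=\xi_{r_j(\cdot,0)} .
\]
The induction hypotheses are the following.
\begin{enumerate}
\item[(H1)] For the length $d_j$, the jet $J_j$ is continuous in time in the norm $|\cdot|_{1/P_j}$, and $|J_j(t)|_{1/P_j}\le P_j$.
\item[(H2)] For every $a$, the function $r_j(\cdot,a)$ is $(P_j,\Gamma_j)$-bounded.
\item[(H3)] The function $r_j(\cdot,0)$ is $P_j$-monotone, and $\Gamma_j(T_j)-\log|z_j(T_j)|\le L_j/100$.
\item[(H4)] If $j$ is even, then $\dot\xi_j(T_j)=0$, and there is $s_j\in[0,T_j)$ such that, at $a=0$,
\[
\int_{s_j}^{T_j}\frac{1+|\dot r_j|}{r_j}\,dt\le\lambda_j^3,\qquad\text{and either}\quad s_j=0\quad\text{or}\quad|z_j(s_j)|\le e^{-\lambda_j^2}|z_j(T_j)| .
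\]
\end{enumerate}
Hypotheses (H2) and (H3) say that the wave at the origin grows almost as fast as any wave with the same slope. The next proposition adds such a wave to the solution.

\begin{proposition}\label{prop:step}
Assume (H1)--(H3) for the indices $0,\dots,j$. Assume that each $J_{i+1}$, $i<j$, was obtained from $J_i$ by this proposition, followed by restriction to $[0,T_{i+1}]$. Let $\psi=\mu\xi_j$, where $\mu$ is real and $|\mu z_j(T_j)|\le m_j$. Then there are a solution $J_{j+1}$ on $[0,T_j]$ satisfying (H1), and a function $\omega:\T^2\to[0,1]$ with $\omega(0)=1$, such that for all $a$ and $t$:
\begin{enumerate}
\item[(a)] $\big\|\big(F_{j+1}-F_j-A_j\omega\psi\,F_j\tau_j\otimes k_j\big)(\cdot,a)\big\|_{C^2[0,T_j]}\le1/A_j$;
\item[(b)] either $\omega(a)\le e^{-A_j}$ or $\|r_j(\cdot,a)-r_j(\cdot,0)\|_{C^1}\le1/A_j$;
\item[(c)] $|J_{j+1}-J_j|\le P_{j+1}g_j+q_j^{-1/3}$;
\item[(d)] $\|J_{j+1}(t)-J_j(t)\|_{C^s(\T^2)}\le C_s\,q_j^{5s+1}e^{\Gamma_j(t)-\Gamma_j(T_j)}$ for all integers $s\ge0$.
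\end{enumerate}
\end{proposition}

The proof occupies the next three subsections, in which we drop the index $j$ where possible. Let $E(t)=e^{\Gamma(t)-\Gamma(T)}$, so that $e^{-P}\le E\le1$. We call a family of operators \emph{tame} if $|\cT|_\rho\le A^C$ for some $\rho\ge A^{-C}$, uniformly in time. Unless stated otherwise the length is $d_{j+1}$. By Lemma \ref{lem:gevrey}, sums and products of tame operators are tame, and so are their inverses if these have norm at most $A^C$. Part (ii) of that lemma, with $\theta=A^{-C}$, gives the following principle:
\begin{equation}\label{eq:principle}
\text{if $\|\cT\|\le A^C$ and $|\cT|_\rho\le\exp(A^C)$ for some $\rho\ge A^{-C}$, then $\cT$ is tame.}
\end{equation}
The radius $\rho$ will be decreased in this way a bounded number of times. The square root of a sum of $j+3$ nonnegative numbers is at least the average of their square roots. So \eqref{eq:length} and \eqref{eq:par} give, for $\rho\ge A^{-C}$,
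\begin{equation}\label{eq:Theta}
\Theta_\rho^2\le\big(C(j+3)/\rho\big)^{2(j+3)}q_0\cdots q_j\le q^{1.02}.
\end{equation}

\subsection{The approximate solution}

We localize to the set where the coefficient $r$ is close to its value at the origin. Put
\[
D(a)=\|r^2(\cdot,a)-r^2(\cdot,0)\|_{H^2(0,T)}^2,\qquad \chi=e^{-A^{12}D},\qquad
\zeta(t,a)=A\mu\chi(a)\,\xi_{r(\cdot,a)}(t),\qquad \omega=\chi g .
\]
By (H3), $|\mu|\le mP$ and $\|\psi\|_{C^2}\le m^2$. If $D(a)\ge A^{-10}$, then $\chi(a)\le e^{-A^2}$, while $\|\xi_{r(\cdot,a)}\|_{C^2}\le P^Ce^P$ by (H2). If $D(a)<A^{-10}$, then $\|r(\cdot,a)-r(\cdot,0)\|_{C^1}\le P^CA^{-5}$. In this case Lemma \ref{lem:pert} and \eqref{eq:amp} give $\|\mu\xi_{r(\cdot,a)}-\psi\|_{C^2}\le m^2A^{-5}$. This proves (b), and in both cases
\begin{equation}\label{eq:zeta}
\|\zeta(\cdot,a)-A\chi(a)\psi\|_{C^2}\le A^{-3}.
\end{equation}
Moreover (H2) and (H3) give $|\zeta|+|\dot\zeta|\le A^C|\mu|e^{\Gamma(t)}\le A^Cq^{0.01}E(t)$.

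The functions $D$, $r^{-2}$ and $r\dot r$ are tame for $d_j$, and $r(0,a)$ does not depend on $a$. The exponential series and Gronwall's inequality in the Banach algebra therefore give $|\zeta|_\rho+|\dot\zeta|_\rho\le\exp(A^C)$. By \eqref{eq:principle},
\begin{equation}\label{eq:zetatame}
(\zeta,\dot\zeta)\quad\text{and}\quad(\zeta,\dot\zeta)/(q^{0.01}E)\quad\text{are tame for }d_j .
\end{equation}

Let $\tilde J$ be the jet given by Lemma \ref{lem:layer}(i) with amplitude $\zeta g$, so that
\[
\tilde F=F+\zeta g\,F\tau\otimes k,\qquad \det\tilde F=1,\qquad \tilde F(0)=I .
\]
Both $\tilde J$ and $(\tilde J-J)/(q^{0.01}E)$ are tame, and $|\tilde J-J|\le A^Cg$. Let $\mathbb P$ be the orthogonal projection onto gradients of divergence free fields. We must estimate three errors:
\[
\cN(\tilde J),\qquad Y_1=(I-\GG)(\tilde F-I),\qquad Y_2=(I-\mathbb P)\big(\dot\zeta(0)g\,\tau\otimes k\big).
\]

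We have $\cN(J)=0$ and $\cN^c(\tilde J)=\cN^c(J)$. Hence $\cN(\tilde J)$ is a sum of boundedly many terms $(\MM-\MM^c)(fg^p)$, with $1\le p\le C$ and with $f/(q^{0.01}E)$ tame for $d_j$. The same is true of $Y_1=(\GG^c-\GG)(\tilde F-F)$. It is also true of $Y_2$, with $\MM=\mathbb P$ and $\MM^c$ the projection onto $\tau\otimes k$; this pair also satisfies \eqref{eq:symbol}. The Fourier coefficients of $g^p$ are nonnegative, are supported on $\Z\kappa$ and have sum one. Its mean is at most $1/q$. By \eqref{eq:symbol} and Lemma \ref{lem:gevrey}(i),
\[
\|(\MM-\MM^c)(fg^p)\|_{L^2}\le\frac Cq\|f\|_{L^2}+\frac CN\|f\|_{H^1}\le A^Cq^{-0.99}E .
\]
The norm $\|\cdot\|_\rho$ of the same term is at most $A^Cq^{0.01}E$, and $q\le e^A$. After dividing $\rho$ by $A$, Lemma \ref{lem:gevrey}(ii) gives
\begin{equation}\label{eq:res}
\|\cN(\tilde J)(t)\|_\rho+\|Y_1(t)\|_\rho\le A^Cq^{-0.99}E(t),\qquad \|Y_2\|_\rho\le A^Cq^{-0.99}E(0).
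\end{equation}

In particular $\|Y_1\|_{L^\infty}\le A^Cq^{-0.48}$, by \eqref{eq:Theta}. Since $\tilde F-Y_1-I$ is a gradient, Lemma \ref{lem:stokes} applies to $\tilde F-Y_1$. By a Neumann series, the operator $S$ at $\tilde F$ has an inverse of norm at most $A^C$. Hence this inverse and $\cA=\cA[\tilde J]$ are tame.

\subsection{Estimate for the linearized equations}

Let $\Gamma^*(t)=\Gamma(t)+Lt/(100P_0)$, so that $e^{\Gamma^*}\le q^{0.01}e^\Gamma$. As is usual in Gevrey estimates for ideal fluids \cite{LO}, we let the radius decrease in time:
\[
\rho(t)=\rho\Big(1-\frac t{2T}\Big),\qquad \tn f=\sup_{0\le t\le T}e^{-\Gamma^*(t)}\|f(t)\|_{\rho(t)} .
\]

\begin{lemma}\label{lem:linear}
There is $\rho\ge A^{-C}$, for which \eqref{eq:res} holds, such that the jet $W=(H,\dot H,\ddot H,\varpi)$ solving $\cN'[\tilde J]W=f$ with $(H,\dot H)(0)=U_0$ satisfies
\[
\tn W\le A^C\big(\|U_0\|_\rho+\tn f\big).
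\]
\end{lemma}

\begin{proof}
In this proof $J_{j+1}$ stands for $\tilde J$. Let $\ell=\max(j-3,0)$ and $K=q_\ell^{1/4}$. We call a quantity \emph{negligible} if it is at most $A^Cq_\ell^{-1/C}$. By \eqref{eq:par}, such a quantity is less than $1/2$. We write $\cT\approx\cT'$ if $\|\cT-\cT'\|$ is negligible.

\emph{Step 1: low frequencies do not see thin layers.} Fix a smooth radial function $\Xi$ with $0\le\Xi\le1$, equal to $1$ for $|n|\le1/4$ and to $0$ for $|n|\ge1/3$. For $\ell\le i\le j$ let $\Xi_i$ be the multiplier $\Xi(n/N_i)$, and let $\Xi_{j+1}=I$.

Let $\ell\le i\le h\le j$. The spectrum of $|\Xi_if|^2$ contains no nonzero multiple of $\kappa_h$. Hence
\[
\int g_h^2|\Xi_if|^2\le\int g_h|\Xi_if|^2=\frac1{q_h}\int|\Xi_if|^2 .
\]
By (c) at the earlier steps and the bound $|\tilde J-J|\le A^Cg$, we get $(J_{h+1}-J_h)\Xi_i\approx0$. Taking adjoints, $\Xi_i(J_{h+1}-J_h)\approx0$. On the other hand, for $h\le i\le j$, the kernel of $\Xi_i$ and Lemma \ref{lem:gevrey}(i) give
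\[
\|[\Xi_i,J_h]\|\le C\|\nabla J_h\|_{L^\infty}/N_i\le A^C\Omega_i/N_i,
\]
which is negligible. Together these facts show that $[\Xi_i,J_h]\approx0$ for all $\ell\le i,h\le j+1$, and that $(\tilde J-J_i)\Xi_i\approx0$.

By the Leibniz rule, $\Xi_i$ then commutes, up to a negligible error, with every operator formed from these jets and bounded multipliers by boundedly many sums, products and inverses of norm at most $A^C$. By telescoping and the resolvent identity, it follows that $(\cA-\cA[J_i])\Xi_i\approx0$. Define
\[
\Pi_\ell=\Xi_\ell,\qquad \Pi_i=\Xi_i-\Xi_{i-1}=\Xi_i(I-\Xi_{i-1})\quad(\ell<i\le j+1).
\]
There are at most five of these multipliers, their sum is $I$, and
\begin{equation}\label{eq:block}
\Pi_i\cA\approx\cA\Pi_i\approx\cA[J_i]\Pi_i .
\end{equation}

\emph{Step 2: frequencies of moderate length.} Suppose that $\Lambda(n)\le2K$. Take a minimizing representation of $n$ in \eqref{eq:length}, and let $h$ be the largest index with $l_h\ne0$. If $h\ge\ell$, then
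\[
|n-l_h\kappa_h|\le4K^2\Omega_h\le q_h,\qquad\text{so}\qquad|n|\ge N_h/2 .
\]
If $\ell\le i\le j$ and either $h<i$ or all $l_h$ vanish, then $|n|\le4K^2\Omega_i<N_i/4$. Therefore, if $n$ lies in the support of $\Pi_i$ with $i>\ell$, we must have $h=i-1$. By \eqref{eq:symbol},
\begin{equation}\label{eq:cone}
(\MM-\MM^{c_{i-1}})\,\Pi_i\one_{\Lambda\le2K}\approx0 .
\end{equation}

For $i>\ell$ define $\cA_i=\cA^{c_{i-1}}[J_i]$. We have
\[
S^{-1}R-(S^c)^{-1}R^c=S^{-1}\big[(R-R^c)-(S-S^c)(S^c)^{-1}R^c\big].
\]
So $\cA[J_i]-\cA_i$ is a sum of terms $\cT(\MM-\MM^{c_{i-1}})\phi$, where $\cT$ is tame and $\phi$ is a tame function of the kind considered in Step 1. By Step 1, $\phi\Pi_i\approx\Pi_i\phi$. By the definition of width, $\|\one_{\Lambda>2K}\,\phi\,\one_{\Lambda\le K}\|\le e^{-\rho K}|\phi|_\rho$, which is negligible. Now \eqref{eq:cone} gives
\begin{equation}\label{eq:model-i}
(\cA[J_i]-\cA_i)\,\Pi_i\one_{\Lambda\le K}\approx0 .
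\end{equation}

If $\ell\ge1$, define $\cA_\ell=\cA[J_\ell]$. If $\ell=0$, define $\cA_0=\cA[J_0]\EE_2$, where $\EE_2$ is the mean in $a_2$. Then \eqref{eq:model-i} also holds for $i=\ell$. Indeed, when $\ell=0$, a frequency in the support of $\Pi_0\one_{\Lambda\le K}$ has all $l_h=0$ and $q_0|n_2|\le K^2$, so that $n_2=0$.

The operators $\cE_i=\Pi_i\cA-\cA_i\Pi_i$ are tame, and $\cE_i\one_{\Lambda\le K}\approx0$ by \eqref{eq:block} and \eqref{eq:model-i}. After halving $\rho$, Lemma \ref{lem:gevrey}(ii) shows that $\epsilon=\max_i|\cE_i\one_{\Lambda\le K}|_\rho$ is negligible.

\emph{Step 3: the model propagators.} We claim that the propagator $\cU_i$ of $\cA_i$ satisfies
\begin{equation}\label{eq:U}
\|\cU_i(t,s)\|\le A^Ce^{\Gamma^*(t)-\Gamma^*(s)},\qquad s\le t .
\end{equation}

Let $i>\ell$. Since $k_{i-1}\cdot\tau_{i-1}=0$, property (a) shows that $|F_i\tau_{i-1}|$ differs from $r_{i-1}$ by at most $P_{i-1}^C/A_{i-1}$ in $C^1$, at every $a$. For $i=j+1$ the two are equal. By (H2) and Lemma \ref{lem:pert}, $|F_i\tau_{i-1}|$ is $(2P_{i-1},\Gamma_{i-1})$-bounded. As $\Gamma^*-\Gamma_{i-1}$ is nondecreasing, Lemma \ref{lem:layer}(ii) gives \eqref{eq:U}.

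If $i=\ell\ge1$, then $\|\cA_\ell\|\le P_{j-3}^C\le L/(100P_0)$ by Lemma \ref{lem:stokes} and \eqref{eq:par}. Gronwall's inequality gives \eqref{eq:U}.

If $i=\ell=0$, then $\EE_2$ commutes with $\cA[J_0]$, and we only need to consider perturbations of \eqref{eq:alfven} that depend on $a_1$ alone. For these, the linearized equations show that
\[
He_2,\qquad \EE H,\qquad (I-\EE)(H_{11}+H_{22}-\zeta_0H_{12})
\]
are affine in $t$. This bounds $H_{11},H_{12},H_{22}$ and $\EE H_{21}$ in $C^2_tL^2$ by $CT$ times the data. By \eqref{eq:incr}, the function $y=(I-\EE)H_{21}$ solves $(I+\DD)\ddot y+y=f_0$, where $f_0$ obeys the same bound in $L^\infty_tL^2$. The energy estimate gives $\|\cU_0(t,s)\|\le CT^2$.

This proves \eqref{eq:U}. Since $\cA_i$ is tame, we also have $|\cU_i(t,s)|_\rho\le\exp(A^C)$. By \eqref{eq:principle}, after a last decrease of $\rho$, the bound \eqref{eq:U} holds for $|\cU_i(t,s)|_\rho$.

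\emph{Step 4: conclusion.} The pair $U=(H,\dot H)$ solves $\dot U=\cA U+f_1$ with $\tn{f_1}\le A^C\tn f$. Since $\cA$ is tame, $\tn U$ is finite. We have
\[
\Pi_iU(t)=\cU_i(t,0)\Pi_iU_0+\int_0^t\cU_i(t,s)\big(\cE_iU+\Pi_if_1\big)(s)\,ds .
\]
Splitting $U(s)$ at $\Lambda=K$ gives
\[
\|\cE_iU(s)\|_{\rho(t)}\le\big(\epsilon+A^Ce^{-\rho K(t-s)/2T}\big)\|U(s)\|_{\rho(s)} .
\]
We insert this, use \eqref{eq:U} and sum over $i$:
\[
\tn U\le A^C\big(\|U_0\|_\rho+\tn f\big)+A^C\Big(\epsilon T+\frac T{\rho K}\Big)\tn U .
\]
The last coefficient is negligible, so the last term can be absorbed. Finally $(\ddot H,\varpi)=S^{-1}(f-RU)$, and $S^{-1}$ and $R$ are tame.
\end{proof}

\subsection{Existence of the exact solution}

We look for $J_{j+1}=\tilde J+W$ with $H(0)=0$ and $\dot H(0)=-Y_2$. Then $F_{j+1}(0)=I$, and $\dot F_{j+1}(0)$ is the gradient of a divergence free field. The equation $\cN(J_{j+1})=0$ reads
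\begin{equation}\label{eq:fixed}
\cN'[\tilde J]W=-\cN(\tilde J)-\mathcal Q(W),
\end{equation}
where $\mathcal Q(W)$ is a sum of boundedly many tame operators applied to monomials in $W$ of degree at least two.

Consider the complete metric space of real jets $W$ that are continuous in time in the norm $\|\cdot\|_{\rho/2}$ and satisfy $\tn W\le q^{-0.9}e^{-\Gamma(T)}$. By \eqref{eq:Theta}, such jets obey
\begin{equation}\label{eq:Wsmall}
\Theta_{\rho/2}\|W(t)\|_{\rho(t)}\le q^{0.51+0.01-0.9}E(t)=q^{-0.38}E(t).
\end{equation}
By Lemma \ref{lem:gevrey}(iv), $\mathcal Q$ has Lipschitz constant at most $A^Cq^{-0.38}$ on this space, for the norm $\tn\cdot$. By \eqref{eq:res},
\[
\tn{\cN(\tilde J)}+\|Y_2\|_\rho\le A^Cq^{-0.99}e^{-\Gamma(T)} .
\]
So Lemma \ref{lem:linear} and the contraction principle give a solution $W$ of \eqref{eq:fixed} in this space.

By \eqref{eq:Wsmall} and Lemma \ref{lem:gevrey}(iv), $|W(t)|_{\rho/4}\le q^{-1/3}E(t)$. As $\tilde J$ is tame and $A^C\le P_{j+1}$, we obtain (H1). Property (a) follows from \eqref{eq:zeta}, and (c) follows from $|\tilde J-J|\le A^Cg$. Finally $|J_{j+1}-J_j|_{\rho/4}\le A^Cq^{0.01}E$ by \eqref{eq:zetatame}, and $\Omega_{j+1}=q^4$. So Lemma \ref{lem:gevrey}(i) gives (d). This proves Proposition \ref{prop:step}. \qed

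\medskip
The following consequence reduces the rest of the induction to ordinary differential equations at the origin.

\begin{lemma}\label{lem:transfer}
In the setting of Proposition \ref{prop:step}, put $r^{(\omega)}=(1-\omega\psi)\,r_j(\cdot,0)$ for $0\le\omega\le1$. Let $\Gamma_{j+1}-\Gamma_j$ be nondecreasing. Suppose that, on some interval $[0,T']\subset[0,T_j]$, every $r^{(\omega)}$ is $(m_j^C,\Gamma_{j+1})$-bounded and $r^{(1)}$ is $m_j^C$-monotone. Then, on $[0,T']$, hypothesis (H2) holds for $j+1$, the function $r_{j+1}(\cdot,0)$ is $P_{j+1}$-monotone, and
\[
\|r_{j+1}(\cdot,0)-r^{(1)}\|_{C^2}\le A_j^{-1/2},\qquad |z_{j+1}-z_{r^{(1)}}|\le\tfrac12|z_{r^{(1)}}| .
\]
\end{lemma}

\begin{proof}
We have $\tau_{j+1}=\tau_j-e_1/A_j$ and $k_j\cdot\tau_{j+1}=-1/A_j$. So (a) gives
\[
F_{j+1}\tau_{j+1}=(1-\omega(a)\psi)F_j\tau_j+O(P_j/A_j)\qquad\text{in }C^2[0,T'] .
\]
Since $1-\omega\psi\ge m_j^{-C}$, it follows that $r_{j+1}=(1-\omega(a)\psi)r_j+O(m_j^C/A_j)$ in $C^2$. By (b), $r_{j+1}(\cdot,a)$ is within $A_j^{-1/2}$ in $C^1$ of either $r_j(\cdot,a)$ or $r^{(\omega(a))}$. Now apply Lemma \ref{lem:pert}.
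\end{proof}

\subsection{The even step: raising the frequency}\label{sec:even}

Let $j\ge0$ be even, and assume (H1)--(H4) up to the index $j$. In this subsection and the next we write $\lambda=\lambda_j$, $P=P_j$ and $m=m_j$.

The function $\xi_j$ has at most $P^C$ critical points in $[0,T_j]$, one of which is $T_j$. Let $\xi^*$ be the largest value of $|\xi_j|$ at these points. Some subinterval of $[\xi^*/2,\xi^*)$ of length $P^{-C}\xi^*$ contains none of these values. Let $t_\circ$ be the first critical point at which $|\xi_j|$ lies above this subinterval. Put
\[
\mu=1/\xi_j(t_\circ),\qquad \psi=\mu\xi_j .
\]
Then $\psi(t_\circ)=1$, and $|\psi|\le1-P^{-C}$ at all earlier critical points. Since $z_j(T_j)$ is real, $|\mu z_j(T_j)|\le P^C$. So Proposition \ref{prop:step} applies and yields $J_{j+1}$. By (H3), (H4) and \eqref{eq:amp},
\begin{equation}\label{eq:psi}
\|\psi\|_{C^3[0,T_j]}\le P^C,\qquad\text{and}\qquad\|\psi\|_{C^1[0,s_j]}\le P^Ce^{-\lambda^2}\ \text{ if }s_j>0 .
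\end{equation}

Let $r_\circ=r_j(t_\circ,0)$ and $\varphi(t)=2r_\circ/(t_\circ-t)$. Define $\bar s<T_{j+1}<t_\circ$ by
\[
\varphi(\bar s)=\varphi_0:=e^{\lambda^2},\qquad \varphi(T_{j+1})=m .
\]
By \eqref{eq:amp}, $\ddot\psi(t_\circ)=-r_\circ^{-2}$. Taylor's formula gives $1-\psi\simeq\varphi^{-2}$ for $\varphi\ge\varphi_0$. In view of \eqref{eq:psi} and $\psi(0)=0$, this implies $\bar s>s_j$. Expanding $\dot\psi$ and $\ddot\psi$ as well, we find that $r=r^{(1)}$ satisfies
\begin{equation}\label{eq:window}
r\simeq r_\circ\varphi^{-2},\qquad \dot\varphi\simeq1/r,\qquad |\dot r|\le C/\varphi,\qquad r|\ddot r|\le C/\varphi^2\qquad\text{on }[\bar s,T_{j+1}].
\end{equation}
Thus the next wave makes about $m$ oscillations in this interval.

We check the hypotheses of Lemma \ref{lem:transfer}, with $\Gamma_{j+1}=\Gamma_j$. On $[0,s_j]$, by \eqref{eq:psi} and Lemma \ref{lem:pert}, each $r^{(\omega)}$ is $(2P,\Gamma_j)$-bounded and $2P$-monotone, and $|z_{r^{(\omega)}}|\simeq|z_j|$. (Nothing is needed here if $s_j=0$.) By (H4), $[s_j,t_\circ]$ splits into at most $\lambda^3+2$ intervals on which $\psi$ is monotone. On all but the last, $P^{-C}\le1-\omega\psi\le2$. On the last, $\psi$ increases to $1$. Hence, for $\bar s\le t\le T_{j+1}$,
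\[
\int_{s_j}^t|\partial_t\log r^{(\omega)}|\le C\lambda^4+C\log\varphi(t).
\]
By \eqref{eq:polar}, on $[0,t]$ the function $r^{(\omega)}$ is $(P',\Gamma_j)$-bounded and $P'$-monotone, with $P'=e^{C\lambda^4}\varphi(t)^C$. For $t=T_{j+1}$ we have $P'\le m^C$, so Lemma \ref{lem:transfer} applies. Again by \eqref{eq:polar} and (H4),
\[
|z_{j+1}(T_{j+1})|\ge m^{-C}|z_j(s_j)|\ge m^{-C}e^{-2\lambda^3}|z_j(T_j)| .
\]
Since $L_j/100+C\log m\le L_{j+1}/100$, hypotheses (H1)--(H3) hold for $j+1$.

We record two more consequences of Lemmas \ref{lem:transfer} and \ref{lem:pert}. The function $r_{j+1}(\cdot,0)$ satisfies \eqref{eq:window}. On $[0,\bar s]$ it is $(Q,\Gamma_j)$-bounded and $Q$-monotone, with $Q=e^{\lambda^5}$.

\subsection{The odd step: parametric resonance}\label{sec:odd}

Now let $r=r_{j+1}(\cdot,0)$, $z=z_{j+1}$ and $\eps=\lambda^{-3}$. By \eqref{eq:window}, the quantity $\beta$ of Lemma \ref{lem:normal} satisfies $\beta^2+|\beta'|\le C\varphi^{-2}$ on $[\bar s,T_{j+1}]$. That lemma with $\psi=0$ gives, on this interval,
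\begin{equation}\label{eq:wkb}
z=|z(\bar s)|\,e^{i\theta}\big(1+O(1/\varphi_0)\big),\qquad \theta(t)=\arg z(\bar s)+\int_{\bar s}^t\frac{dt'}r .
\end{equation}
We apply Proposition \ref{prop:step} at the index $j+1$, with
\[
\mu=\eps\,r(T_{j+1})^\sigma/|z(\bar s)|,\qquad \psi=\mu\xi_{j+1},
\]
and obtain $J_{j+2}$. This is allowed because $|\mu z(T_{j+1})|\le1$. Again put $r^{(\omega)}=(1-\omega\psi)r$.

On $[0,\bar s]$ we have $\|\psi\|_{C^1}\le Q^Cm^{-2}\le1/m$. By Lemma \ref{lem:pert}, each $r^{(\omega)}$ is $(2Q,\Gamma_j)$-bounded and $2Q$-monotone there, and
\begin{equation}\label{eq:inphase}
z_{r^{(1)}}(\bar s)=z(\bar s)\big(1+O(\eps)\big).
\end{equation}

On $[\bar s,T_{j+1}]$, by \eqref{eq:wkb} and \eqref{eq:window},
\[
w=\psi-ir\dot\psi=\mu r^{-\sigma}z=\varrho e^{i\theta}\big(1+O(\eps)\big),\qquad
\varrho=\eps\Big(\frac{r(T_{j+1})}r\Big)^\sigma\simeq\eps\Big(\frac\varphi m\Big)^{2\sigma}.
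\]
Apply Lemma \ref{lem:normal} to $\omega\psi$, and write $V=e^{i\theta}(x_1+ix_2)$. Using $|\beta|\varrho\le\eps\varrho^2+\beta^2/\eps$, we get
\[
x_1'=(\mathsf b-\mathsf a)\omega^2\varrho^2x_2,\qquad x_2'=(\mathsf b+\mathsf a)\omega^2\varrho^2x_1,
\]
up to errors $O\big((\eps\varrho^2+\eps^{-1}\varphi^{-2})|V|\big)$. Both $\mathsf b-\mathsf a$ and $\mathsf b+\mathsf a$ are positive, by \eqref{eq:ab}. So Lemma \ref{lem:cone} applies, with $\omega^2$ in place of $\omega$, to
\[
y_\pm=\sqrt{\mathsf b+\mathsf a}\,x_1\pm\sqrt{\mathsf b-\mathsf a}\,x_2,\qquad
\gamma=\sqrt{\mathsf b^2-\mathsf a^2}\,\frac{\varrho^2}r,\qquad e=\frac{\dot\varphi}{\eps\varphi^2}.
\]
Indeed $\int e\le1/(\eps\varphi_0)\le\eps$. Let $G(t)=\int_{\bar s}^t\gamma$ for $t\ge\bar s$, and $G=0$ before $\bar s$. Then
\begin{equation}\label{eq:G}
dG\simeq\eps^2(\varphi/m)^{4\sigma}d\varphi\quad\text{on }[\bar s,T_{j+1}],\qquad G(T_{j+1})\simeq\eps^2m .
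\end{equation}
Define $\Gamma_{j+2}=\Gamma_{j+1}+(1+C\eps)G$, with $C$ as in Lemma \ref{lem:cone}. Every $r^{(\omega)}$ is then $(m^C,\Gamma_{j+2})$-bounded on $[0,T_{j+1}]$.

By \eqref{eq:inphase}, the solution $Z=z_{r^{(1)}}$ has $x_2=O(\eps)x_1$ at time $\bar s$. So $|y_-|\le2|y_+|$ at that time, and Lemma \ref{lem:cone} gives
\begin{equation}\label{eq:gain}
\log\frac{|Z(t)|}{|Z(s)|}\ge(1-C\eps)\big(G(t)-G(s)\big)-C,\qquad \bar s\le s\le t\le T_{j+1}.
\end{equation}
In particular $r^{(1)}$ is $m^C$-monotone. Lemma \ref{lem:transfer} now gives (H2) and the first part of (H3) for $j+2$. It also shows that \eqref{eq:gain} holds for $z_{j+2}$. By \eqref{eq:wkb}, \eqref{eq:inphase} and (H3) for $j+1$, for every $t\in[\bar s,T_{j+1}]$,
\[
\Gamma_{j+2}(t)-\log|z_{j+2}(t)|\le L_{j+1}+C\eps^3m\le Cm\lambda^{-9}\le L_{j+2}/100 .
\]

At $a=0$ we have $r_{j+2}\simeq r$ and $|\dot r_{j+2}|\le C\eps$ on $[\bar s,T_{j+1}]$. By \eqref{eq:polar}, both $\arg z$ and $\arg z_{j+2}$ increase there at a rate comparable to $\dot\varphi$. Let $T_{j+2}$ be the last critical point of $\xi_{j+2}$ in this interval, so that $\varphi(T_{j+2})\ge m-C$. Define $s_{j+2}$ by $\varphi(s_{j+2})=m-\lambda_{j+2}^{5/2}$. The integral in (H4) is at most $C\lambda_{j+2}^{5/2}$. By \eqref{eq:G} and \eqref{eq:gain},
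\[
\log\frac{|z_{j+2}(T_{j+2})|}{|z_{j+2}(s_{j+2})|}\ge\frac{\eps^2\lambda_{j+2}^{5/2}}C-C\ge\lambda_{j+2}^2 .
\]
Thus (H1)--(H4) hold for $j+2$, and the induction is closed.

We also select a time at which the magnetic field is already large and the later waves are still small. Let $t_j$ be a critical point of $\psi$ with $\varphi_0\le\varphi(t_j)\le2\varphi_0$. Then
\begin{equation}\label{eq:order}
s_j<t_j<s_{j+2}<T_{j+3}\le T_{j+2}.
\end{equation}
At $t_j$ we have $r|\psi|=r|w|\ge m^{-C}$. Since $k_{j+1}\cdot e_1=1$, property (a) gives
\begin{equation}\label{eq:large}
|F_{j+2}(t_j,0)e_1|\ge A_{j+1}m^{-C}-P_{j+1}-1\ge P_{j+1}.
\end{equation}
By \eqref{eq:G} and \eqref{eq:order},
\begin{equation}\label{eq:reserve}
\Gamma_i(T_i)-\Gamma_i(t_j)\ge m_j\lambda_j^{-6}/C\ge\lambda_jL_i/C\qquad\text{for }i=j+2,\ j+3 .
\end{equation}

\subsection{The first wave and passage to the limit}\label{sec:limit}

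It remains to start the induction. Let $\eps=\eps_0=\lambda_{-2}^{-3}$ in \eqref{eq:alfven}. Choose a rational $c_0>0$, with denominator at most $P_0$, such that $|\sqrt{1+c_0^2}-2/\omega_0|\le\eps^2$. Then $r_0^2=c_0^2+(1+c_0\zeta_0)^2$, so
\[
\frac1{r_0}=\frac{\omega_0}2-\frac{c_0\zeta_0}{(1+c_0^2)^{3/2}}+O(\eps^2),\qquad
\frac{\dot r_0}{r_0}=\frac{c_0\dot\zeta_0}{1+c_0^2}+O(\eps^2).
\]
Put $z=e^{i\omega_0t/2}V$ in \eqref{eq:z}. The terms of order $\eps$ in the equation for $V$ are periodic in $t$. A periodic change of unknown of the form $I+O(\eps)$ replaces them by their time average, and gives
\[
\dot V=-\eps\gamma_0\cos a_1\,\bar V+O(\eps^2|V|),\qquad \gamma_0=\frac{\sigma c_0\omega_0}{2(1+c_0^2)} .
\]
We apply Lemma \ref{lem:cone} with $y_+=\operatorname{Im}V$, $y_-=\operatorname{Re}V$, $\gamma=\eps\gamma_0$ and $\omega=\cos a_1$. It gives (H2) with $\Gamma_0(t)=(1+C\eps)\eps\gamma_0t$. The solution $z_0$ has $V(0)=-i+O(\eps)$, so the lemma also gives
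\[
\log\frac{|z_0(t)|}{|z_0(s)|}\ge(1-C\eps)\eps\gamma_0(t-s)-C,\qquad s\le t .
\]
Let $T_0$ be the last critical point of $\xi_0$ before $\eps m_{-2}$, so that $T_0\ge\eps m_{-2}-C$. Let $s_0=T_0-\lambda_0^{5/2}$. Hypothesis (H1) is clear. Hypothesis (H3) holds because $C\eps^3m_{-2}\le L_0/100$, and (H4) follows as in section \ref{sec:odd}. Moreover \eqref{eq:reserve} holds for $j=-2$, with $t_{-2}=0$. All the times $T_j$ exceed $s_0\ge1$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:order}, the times $t_j$, $j$ even, increase strictly to a limit $T^*\le\inf_iT_i<\infty$. Let $j\ge-2$ be even, $i\in\{j+2,j+3\}$ and $t\le t_j$. By (d) and \eqref{eq:reserve},
\begin{equation}\label{eq:sum}
\|J_{i+1}(t)-J_i(t)\|_{C^s}\le C_s\,q_i^{\,5s+1-\lambda_j/C}.
\end{equation}
Since $\lambda_j\to\infty$, the jets $J_i$ converge in every $C^s$, uniformly on compact subintervals of $[0,T^*)$. The limit $J$ is a solution on $[0,T^*)$. By \eqref{eq:large}, and \eqref{eq:sum} with $s=0$,
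\[
|F(t_j,0)e_1|\ge P_{j+1}-1\longrightarrow\infty .
\]
Finally, fix $s$ and $\delta$. By \eqref{eq:alfven} and \eqref{eq:sum} at $t=0$, the norm $\|\dot F(0)\|_{C^s}$ tends to zero as $\lambda_{-2}\to\infty$. So $\|u^{in}\|_{C^s}\le\delta$ when $\lambda_{-2}$ is large.
\end{proof}

\section{The blow-up time as $\alpha\to0^+$}

In Theorem \ref{thm:main} the solution stays close to the uniform field for a long time. If the perturbation is only required to be small in energy, the singularity can form very quickly.

\begin{theorem}\label{thm:fast}
Let $\alpha>0$, $b\ne0$, $\vartheta\in\{0,1\}$ and $\nu=\eta=0$, and consider \eqref{eq:model} on $\T^2$ or $\T^3$. For every $p\in[2,\infty)$ and $\delta>0$ there is a divergence free $u^{in}\in C^\infty$ with $\|u^{in}\|_{W^{1,p}}\le\delta$ such that the smooth solution with data $(u^{in},be_1)$ satisfies \eqref{eq:blow} at a time
\[
T^*\le\frac{\pi\alpha}{2|b|} .
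\]
\end{theorem}

\begin{proof}
After rescaling time we may assume that $b=\alpha$. We start the induction of section 3 from $\eps_0=0$ and $c_0=0$. Then $F_0=I$, $r_0=1$ and $\xi_0=\sin t$. Hypotheses (H1)--(H4) hold with $T_0=\pi/2$, $\Gamma_0=0$ and $s_0=0$. In the first even step $t_\circ=\pi/2$, so all the times $T_j$ exceed $1$.

The estimates \eqref{eq:large} and \eqref{eq:sum} hold for all even $j\ge0$. As before, the limit is a smooth solution that blows up at a time $T^*\le\pi/2$. Since $\|g_j\|_{L^p}\le q_j^{-1/p}$, property (c) gives
\[
\|\nabla u^{in}\|_{L^p}\le\sum_{j\ge0}\big(P_{j+1}q_j^{-1/p}+q_j^{-1/3}\big).
\]
By \eqref{eq:par}, this tends to zero as $\lambda_{-2}\to\infty$.
\end{proof}

In particular, there are smooth data that converge in $W^{1,p}$, as $\alpha\to0^+$, to the steady state $(0,be_1)$ of the ideal MHD equations, while the lifespans of the MHD-$\alpha$ solutions tend to zero. We do not claim that these data are bounded in the stronger norms in which the ideal MHD equations are locally well-posed.

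\section{Discussion}

We have shown that smooth solutions of the ideal MHD-$\alpha$ model, and of the ideal two-dimensional Leray-$\alpha$-MHD model, can blow up in finite time for every width of the filter. Thus the global regularity proved in \cite{LT} depends on dissipation as well as on the modified nonlinearity. In this respect the model differs from the Leray-$\alpha$ Burgers equation and from the Voigt regularization of \cite{LaT}. The singularity is magnetic in origin, since it occurs in two dimensions, where the model is globally regular for $B=0$.

Our solutions are periodic, and their magnetic field has a nonzero mean. We have not treated decaying data in the whole space or fields of mean zero, and we do not claim that the blow-up is stable. The proof uses the fact that the ideal equations are an ordinary differential equation in Lagrangian variables, so it does not cover the weak fractional dissipation left open in \cite{Ye}. It also does not apply to smooth solutions of the three-dimensional Euler-$\alpha$ equations, which carry no Alfv\'en waves.

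\end{document}
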